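\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\tv}{\mathrm{TV}\,}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\arsinh}{arsinh}

\title{Global weak solutions for the plane-symmetric Einstein--Euler system\\ and their convergence to the Friedmann universe}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a self-gravitating perfect fluid with pressure $K\varrho$, $0<K<1$, on the three-torus, in plane symmetry and with zero cosmological constant. The expansion is decelerated and does not prevent shock waves. For all initial data of bounded variation, of any size and away from the vacuum, we construct an entropic solution that converges to the flat Friedmann solution with explicit rates. The proof relies on a front tracking scheme and on a weighted functional, whose damping coefficient is bounded away from one for shocks of any strength.
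\end{abstract}

\section{Introduction}

The subject of this paper is the Einstein--Euler system
\begin{equation}\label{EE}
G_{ab}=(1+K)\varrho\,u_au_b+K\varrho\,g_{ab}
\end{equation}
on $[1,+\infty)\times\T^3$, where $\T=\R/\mathbb Z$. Here $G_{ab}$ is the Einstein tensor of the metric $g$, while $\varrho>0$ and $u$ are the energy density and the four-velocity of the fluid. The constant $K\in(0,1)$ is the square of the sound speed, and $K=1/3$ describes radiation. We assume plane symmetry and use the area radius $t$ as time:
\begin{equation}\label{metric}
\begin{aligned}
g&=-e^{2\mu}dt^2+e^{2\lambda}dx^2+t^2(dx_2^2+dx_3^2),\\
u&=e^{-\mu}\cosh\phi\;\partial_t+e^{-\lambda}\sinh\phi\;\partial_x .
\end{aligned}
\end{equation}
The unknowns $\mu,\lambda,\varrho$ and the rapidity $\phi$ depend on $(t,x)$. We denote
\[
\alpha=\frac{1-K}2,\qquad \beta=\frac{1+3K}2,\qquad\text{so that}\quad 3\alpha+\beta=2 .
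\]
Up to constant rescalings, the flat Friedmann (FLRW) solution is
\begin{equation}\label{FLRW}
\mu=\beta\log t,\qquad \lambda=\log t,\qquad \phi=0,\qquad \varrho=3\,t^{-3(1+K)} .
\end{equation}

A basic question in mathematical cosmology is whether an inhomogeneous universe approaches a Friedmann solution at late times. With a positive cosmological constant and $K<1/3$, the Friedmann solutions are stable under small smooth perturbations \cite{RSp,Speck12}, because the accelerated expansion suppresses shocks. The expansion of \eqref{FLRW} is decelerated, and smooth solutions cannot be expected to persist. Their breakdown in plane symmetry was proved in \cite{RSt}, and the simulations of \cite{Marshall} show shocks arising from small perturbations of \eqref{FLRW}. We refer to \cite{Speck13,FMOOW,OO} for fluids on fixed backgrounds and to \cite{BFW} for a polytropic pressure law. The question must therefore be asked for weak solutions.

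In flat spacetime, Smoller and Temple \cite{ST} extended Nishida's large data theorem \cite{Nishida} to the pressure $K\varrho$. Shock wave solutions of the Einstein equations were constructed locally in time in \cite{GT,BLSS}. In Gowdy symmetry, which includes \eqref{metric}, a global areal foliation was obtained in \cite{LR} for finite energy and in \cite{GrL} for bounded variation; see \cite{LL1,LL2} for recent developments. To our knowledge, the late-time behavior of these spacetimes has not been determined, even for small plane-symmetric perturbations of \eqref{FLRW}.

Theorem~\ref{thm:main} settles this problem in plane symmetry, for every $K\in(0,1)$ and with no restriction on the size of the data. There is a global entropic solution that becomes homogeneous and isotropic, and its total variation decays like the inverse of the conformal time.

The starting point is an idea of Amadori, Baiti, Corli and Dal Santo \cite{ABCD}, which refines \cite{AG,AC}. For an isothermal two-phase flow, they bound the wave reflected by a shock of size $r$ through the damping coefficient $(\cosh r-1)/(\cosh r+1)$. They then give shocks a weight as large as the inverse of this coefficient, so that the decrease of the total strength pays for the reflected waves. Such weights also give decay in a flocking model \cite{ACh}. To apply the idea to \eqref{EE} we need the following ingredients:
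\begin{itemize}
\item[-] the relativistic damping coefficient is at most $\bigl(\frac{1-\sqrt K}{1+\sqrt K}\bigr)^2$, so one weight serves for waves of every size (Lemma~\ref{lem:inter});
\item[-] waves are counted by a covariant measure, for which gravity is an additive source with finite integral over the whole future (Proposition~\ref{prop:global});
\item[-] the weighted width of a rarefaction is exactly preserved when it crosses a shock of the other family (Lemma~\ref{lem:front}), and this makes the functional contract (Proposition~\ref{prop:decay}).
\end{itemize}
The second point is in the spirit of Liu's scheme \cite{Liu} and of the locally inertial scheme of \cite{GT}. The third combines Lax's integrating factor \cite{Lax} with the spreading of rarefactions \cite{GL,BC}.

The paper is organized as follows. The result is stated in Section~\ref{sec:main}. Section~\ref{sec:RP} describes the waves and Section~\ref{sec:scheme} the algorithm. Section~\ref{sec:inter} contains the interaction estimates and the uniform bounds. In Section~\ref{sec:conv} we prove the decay, pass to the limit and compare the result with earlier ones. A short appendix gives the geometric meaning of the wave measure.

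\section{Main Result}\label{sec:main}

We use rescaled variables as in \cite{LR,GrL}:
\[
s=\log t,\qquad \rho=t^2e^{2\mu}\varrho,\qquad \sigma=\tfrac12\log\rho,\qquad A=e^{\lambda-\mu}/t,\qquad U=(\phi,\sigma).
\]
The Friedmann state is $\bar U=(0,\frac12\log3)$. The energy, the momentum and the momentum flux are
\[
m=\rho(\cosh^2\phi+K\sinh^2\phi),\qquad j=(1+K)\rho\sinh\phi\cosh\phi,\qquad p=m-2\alpha\rho .
\]
For the metric \eqref{metric}, the Einstein equations (see \cite{Rein,LR}) are
\begin{gather}
\lambda_s=\tfrac12(m-1),\qquad \mu_s=\tfrac12(p+1),\qquad \mu_x=-\tfrac12Aj,\label{E1}\\
(\mu_x/A)_x-(A\lambda_s)_s-A(\lambda_s-\mu_s)=KA\rho .\label{E2}
\end{gather}
The first two equations give $A_s$, the last two in \eqref{E1} must be compatible, and \eqref{E1} can be inserted into \eqref{E2}. This leads to the closed system
\begin{equation}\label{system}
\left\{\begin{aligned}
(Am)_s+j_x&=-\beta A\rho,\\
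(Aj)_s+p_x&=0,\\
A_s&=(\alpha\rho-2)A,
\end{aligned}\right.
\end{equation}
whose first two lines are the Euler equations. We prescribe $(U,A)=(U_o,A_o)$ at $s=0$. Since $\mu$ is periodic, the data must satisfy the constraint
\begin{equation}\label{constraint}
\int_\T A_o\,j(U_o)\,dx=0 .
\end{equation}
Conversely, let $(U,A)$ be a locally bounded weak solution of \eqref{system} and assume \eqref{constraint}. Choose a periodic primitive $\mu_o$ of $-\frac12A_oj(U_o)$ and set
\[
\mu=\mu_o+\tfrac12\int_0^s(p+1)\,ds,\qquad \lambda=\mu+s+\log A .
\]
Then \eqref{E1} and \eqref{E2} hold in the sense of distributions.

The second law of thermodynamics requires $\nabla_a(\varrho^{1/(1+K)}u^a)\ge0$. By \eqref{E1}, with $(\eta,q)=\rho^{1/(1+K)}(\cosh\phi,\sinh\phi)$, it reads
\begin{equation}\label{entropy}
(A\eta)_s+q_x\ge A\Sigma,\qquad \Sigma=\frac{\eta}{1+K}\,(\alpha K\rho-\beta-2K).
\end{equation}
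An \emph{entropic solution} is a weak solution of \eqref{system} and \eqref{entropy} such that $U$ is continuous in time with values in $L^1(\T)$ and is bounded in $BV(\T)$ on bounded time intervals.

\begin{theorem}\label{thm:main}
Let $0<K<1$ and $M>0$, and set $\beta_*=\min\{\beta,3\alpha\}$. There are constants $C,\vartheta>0$, depending only on $K$ and $M$, with the following property. If the initial data satisfy \eqref{constraint} and
\[
\|U_o\|_{L^\infty}+\tv U_o+\|\log A_o\|_{L^\infty}\le M,
\]
then \eqref{system} has an entropic solution defined for all $t\ge1$, such that:
\begin{enumerate}[(i)]
\item the fluid becomes homogeneous,
\[
\tv\phi(t)+\tv\log\varrho(t)+\|\phi(t)\|_{L^\infty}\le C\,t^{-\beta};
\]
\item there are a constant $\mu_\infty$ and a function $\lambda_\infty\in L^\infty(\T)$ such that
\[
\|\rho-3\|_{L^\infty}+\|\mu-\beta\log t-\mu_\infty\|_{L^\infty}+\|\lambda-\log t-\lambda_\infty\|_{L^\infty}\le C\,t^{-\beta_*};
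\]
\item the Friedmann state is stable,
\[
\sup_{t\ge1}\|U(t)-\bar U\|_{L^2}\le C\,\|U_o-\bar U\|_{L^2}^{\vartheta}.
\]
\end{enumerate}
\end{theorem}

The function $\lambda_\infty$ is removed by taking $\int e^{\lambda_\infty}dx$ as space coordinate. Thus \emph{(ii)} says that the metric and the density are those of a flat Friedmann solution, up to relative errors $O(t^{-\beta_*})$. For radiation $\beta=\beta_*=1$.

We do not prove uniqueness: the theorem concerns the solutions produced by the scheme below. We also leave open the case of Gowdy symmetry, where gravitational waves are present.

\section{The Riemann problem and the wave measure}\label{sec:RP}

Set $Q=(m,j)$ and $H=(j,p)$. The principal part of \eqref{system} is the flat system $Q(U)_s+H(U)_\xi=0$, with $d\xi=A\,dx$. We first recall its waves from \cite{ST}. Denote
\[
\gamma_o=\artanh\sqrt K,\qquad \kappa=\tanh2\gamma_o=\frac{2\sqrt K}{1+K}<1 .
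\]
The characteristic speeds of the families $1$ and $2$ are $\tanh(\phi-\gamma_o)$ and $\tanh(\phi+\gamma_o)$. The Riemann invariants are
\[
w_1=\tfrac12(\phi/\kappa-\sigma),\qquad w_2=\tfrac12(\phi/\kappa+\sigma).
\]
We write $[\,\cdot\,]$ for the jump from a left state $U_l$ to a right state $U_r$, and $\eps^\pm=\max\{\pm\eps,0\}$. Across an $i$-rarefaction $w_i$ increases and $w_{3-i}$ is constant. The Rankine--Hugoniot conditions give $[m][p]=[j]^2$, that is
\[
\sinh|[\phi]|=\kappa\sinh|[\sigma]| .
\]
Admissible shocks have $[\phi]<0$, with $[\sigma]>0$ in the first family and $[\sigma]<0$ in the second. In the rest frame of a shock, the fluid enters with a speed $v\in(\sqrt K,1)$ and leaves with speed $K/v$. The quantity $\rho v/(1-v^2)$, evaluated with the density and the speed of either side, has the same value on both sides.

Let $b(r)=\kappa^{-1}\arsinh(\kappa\sinh r)$ for $r\ge0$, and define $\Psi$ by
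\[
\Psi\Bigl(\frac{b(r)+r}2\Bigr)=\frac{b(r)-r}2 .
\]
The derivative $b'=\cosh r\,(1+\kappa^2\sinh^2r)^{-1/2}$ increases from $1$ to $1/\kappa$, and $\Psi'=(b'-1)/(b'+1)$. Hence $\Psi$ is convex, $\Psi(0)=0$ and
\begin{equation}\label{c}
0\le\Psi'\le c:=\frac{1-\kappa}{1+\kappa}=\Bigl(\frac{1-\sqrt K}{1+\sqrt K}\Bigr)^2<1 .
\end{equation}
The function $\Psi'$ is the damping coefficient. In the limit $\kappa\to0$ it becomes the coefficient $(\cosh r-1)/(\cosh r+1)$ of \cite{ABCD}, whose supremum is $1$.

An \emph{$i$-wave of strength $\eps$} is a jump with $[w_i]=\eps$ and $[w_{3-i}]=-\Psi(\eps^-)$. It is a rarefaction if $\eps\ge0$ and a shock if $\eps<0$. The jump does not depend on the left state. The Riemann problem amounts to
\begin{equation}\label{RP}
[w_1]=\eps_1-\Psi(\eps_2^-),\qquad [w_2]=\eps_2-\Psi(\eps_1^-).
\end{equation}
By \eqref{c} and the contraction principle it has a unique solution, and $|\eps_1|+|\eps_2|\le C_o|[U]|$. From now on $C_o$ denotes constants depending only on $K$.

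We assign to a wave the speed $\tanh\chi$, where
\begin{equation}\label{chi}
\chi=\phi_r-\gamma(\eps)\quad\text{for a $1$-wave},\qquad \chi=\phi_l+\gamma(\eps)\quad\text{for a $2$-wave}.
\end{equation}
Here $\gamma(\eps)=\gamma_o$ for rarefactions and $\gamma(\eps)=\artanh(K/v)\in(0,\gamma_o)$ for shocks, which therefore have their exact speed. To measure the width of the $2$-rarefactions we introduce
\[
\omega=\sqrt\rho\,\cosh(\phi+\gamma_o),\qquad \tilde\omega=\sqrt\rho\,\sinh(\phi+\gamma_o),
\]
and the relative flux
\[
\Pi=\tilde\omega-\omega\tanh\chi=\sqrt\rho\;\frac{\sinh(\phi+\gamma_o-\chi)}{\cosh\chi}.
\]

\begin{lemma}\label{lem:front}
Consider a wave of strength $\eps$ with states in a compact set, on which the constants below depend.
\begin{enumerate}[(i)]
\item For a shock, $[H]-\tanh\chi\,[Q]=0$ and $[q]-\tanh\chi\,[\eta]\ge0$. For a rarefaction both quantities are $O(\eps^2)$.
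\item For a $1$-shock $[\Pi]=0$, and for a $1$-rarefaction $[\Pi]=O(\eps^2)$.
\item For a $2$-rarefaction $\Pi_l=0$ and $\Pi_r\ge\eps/C$. For a $2$-shock $|\Pi_l|+|\Pi_r|\le C|\eps|$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{(i)} Along the rarefaction curves $(dH,dq)$ is the characteristic speed times $(dQ,d\eta)$, which gives the second assertion. For a shock, $[q]-\tanh\chi\,[\eta]$ has the sign of the outgoing minus the incoming entropy flux in its rest frame. Since $\rho v/(1-v^2)$ is continuous, this is the sign of $\Phi(K/v)-\Phi(v)$, with $\Phi(v)=v^K(1-v^2)^\alpha$. The difference vanishes at $v=\sqrt K$, and
\[
v\,\frac{d}{dv}\log\frac{\Phi(K/v)}{\Phi(v)}=\frac{(1+K)(v^2-K)^2}{(1-v^2)(v^2-K^2)}\ge0 .
\]

\emph{(ii)} For a $1$-shock, $\tanh(\phi-\chi)$ equals $v$ on the left and $K/v$ on the right. On the left we have
\[
\Pi=\frac{\cosh\gamma_o}{\cosh\chi}\,\sqrt{\frac{\rho v}{1-v^2}}\;\frac{v+\sqrt K}{\sqrt v}.
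\]
The square root is continuous across the shock, and the last factor is invariant under $v\mapsto K/v$. For a $1$-rarefaction, $\Pi_l/\Pi_r=e^{\eps}\sinh(2\gamma_o-\kappa\eps)/\sinh2\gamma_o=1+O(\eps^2)$, because $\kappa=\tanh2\gamma_o$.

\emph{(iii)} For a rarefaction, $\phi+\gamma_o-\chi$ equals $0$ on the left and $\kappa\eps$ on the right. For a shock we use the Lax inequalities $\phi_r+\gamma_o<\chi<\phi_l+\gamma_o$.
\end{proof}

Next, we turn to the source terms. Define
\[
\Gamma=\tfrac12Q-\Bigl(\frac\beta{2\alpha},0\Bigr),\qquad \Xi=\tfrac12H+\Bigl(0,1-\frac\beta{2\alpha}\Bigr),\qquad \cK=\beta\Bigl(\frac1\alpha-\rho\Bigr).
\]

\begin{lemma}\label{lem:identity}
Denoting Jacobians by a subscript $U$, we have
\[
Q_U\Xi-H_U\Gamma+(\alpha\rho-2)Q=(-\beta\rho,0),\qquad \eta_U\Xi-q_U\Gamma+(\alpha\rho-2)\eta=\Sigma .
\]
\end{lemma}

\begin{proof}
For the first identity, insert
\[
\partial_\phi(m,j,p)=(2j,\,m+p,\,2j),\qquad \partial_\sigma(m,j,p)=2(m,j,p),\qquad \alpha\rho=\tfrac12(m-p).
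\]
The quadratic terms cancel, and what remains is $\bigl(-\frac\beta{2\alpha}(m-p),0\bigr)$. For the second, insert $\partial_\phi(\eta,q)=(q,\eta)$ and $\partial_\sigma(\eta,q)=\frac2{1+K}(\eta,q)$, and use $\eta p-qj=K\rho\eta$ and $\eta m-qj=\rho\eta$.
\end{proof}

Thus smooth solutions satisfy $AQ_U(U_s-\Xi)+H_U(U_x+A\Gamma)=0$. We call $W=U_x+A\Gamma$ the \emph{wave measure}. By \eqref{system},
\begin{equation}\label{W}
W_s=(U_s-\Xi)_x+(A\cK,0).
\end{equation}
The only source in \eqref{W} is $A\cK$, and it contains no derivative of $U$. The scheme is designed to preserve this structure.

\section{Approximate solutions}\label{sec:scheme}

Let $\tau\in(0,1]$ be a parameter, to be fixed in Section~\ref{sec:conv}. The time step $h<1/2$ is such that $\tau/h$ is an integer. We set $s_n=nh$ and $N=\lceil h^{-1/2}\rceil$, and we cut $\T$ into $N$ equal half-open arcs $I_k$.

We construct functions $A_n(x)$, $U_n(x)$, starting from $A_o$, $U_o$, and an approximate solution $U(s,x)$. On $[s_n,s_{n+1})$ the coefficients $A_n$ and $\Gamma_n=A_n\Gamma(U_n)$ are frozen. The measure $W=U_x+\Gamma_n\,dx$ is a finite sum of Dirac masses, called \emph{fronts}, and $U_s=0$ away from them. Each front carries the jump of a wave and is either \emph{physical} or \emph{non-physical}.

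The fronts are kept in an ordered periodic list. Several of them may have the same position; their left and right states are then found by adding the jumps in the order of the list. The rules are the following.

\begin{enumerate}[\em (i)]
\item \emph{Motion.} In the variable $\xi=\int A_n\,dx$, a physical front has the speed $\tanh\chi$ of \eqref{chi}. A non-physical front has speed $1$.

\item \emph{Interactions.} Two consecutive fronts interact when they have the same position and the left one is strictly faster. If they are physical and of the same family, they \emph{merge}: we replace them by the two waves given by \eqref{RP}. The wave of their own family is a physical front, which we keep even if its strength is zero. The reflected wave is a non-physical front, placed on its right. In all other cases the two fronts exchange places and keep their strengths.

\item \emph{Source step.} At time $s_{n+1}$ we set, with all integrals taken over $(s_n,s_{n+1})$,
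\begin{gather*}
U_{n+1}=U(s_{n+1}-)+\int\Xi(U)\,ds,\qquad A_{n+1}=A_n\Bigl(1+\int(\alpha\rho-2)\,ds\Bigr),\\
Z_n=\partial_x\int\Xi(U)\,ds+(\Gamma_{n+1}-\Gamma_n)\,dx .
\end{gather*}
Then $\partial_xU_{n+1}+\Gamma_{n+1}\,dx=W(s_{n+1}-)+Z_n$. We cut $\T$ into finitely many points and open arcs, each arc having $|Z_n|$-measure at most $h^2$, and concentrate $Z_n$ at one point of each arc. This changes $U_{n+1}$ by at most $h^2$ and defines $U(s_{n+1})$. The new Dirac masses are resolved by \eqref{RP} and inserted as physical fronts. The old fronts are kept, and the non-physical ones become physical.

\item \emph{Projection.} If $s_n$ is a multiple of $\tau$, we then replace the restriction of $W$ to each $I_k$ by the mass $W(I_k)$ at the midpoint, and resolve it by \eqref{RP}. This changes $U$ in $I_k$ by at most $|W|(I_k)$. At $s=0$ we apply this step to $\partial_xU_o+\Gamma_0\,dx$.
\end{enumerate}
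In \emph{(iii)} and \emph{(iv)} every rarefaction is split into fronts of strength at most $h$. Non-physical fronts are used as in \cite{Bressan}, but each of them lives for one time step at most.

\begin{lemma}\label{lem:defined}
The approximate solution is defined for all $s\ge0$, and physical rarefactions have strength at most $h$.
\end{lemma}

\begin{proof}
Between interactions, the states beside a front are constants minus a fixed primitive of $\Gamma_n$, which is Lipschitz in $\xi$. So the fronts solve Lipschitz differential equations, and two of them can meet only if the left one is strictly faster.

In a time step the number of fronts per period is constant. Each merging lowers the number of physical fronts, so there are finitely many mergings. By \eqref{chi}, a $1$-front never interacts with a $2$-front on its right, when both are physical. A physical front never interacts with a non-physical one on its right. Hence, on the covering line, two given fronts exchange places at most once. Each front can reach only finitely many others in a step, so the number of interactions is finite.

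By \eqref{chi} again, two rarefactions of the same family do not merge. Suppose that waves $\delta_1,\delta_2$ merge and transmit a wave $\eps>0$. By \eqref{RP},
\[
\eps=\delta_1+\delta_2+\Psi\bigl(\Psi(\delta_1^-)+\Psi(\delta_2^-)\bigr)\le\delta_1^++\delta_2^+ .
\]
At most one of the two waves is a rarefaction, so $\eps\le h$.
\end{proof}

\section{Interactions}\label{sec:inter}

Let $R$ and $S$ be the total strengths of the rarefactions and of the shocks in a period, non-physical fronts included. We define
\[
F=\sum_{\text{fronts}}f(\eps^-),\qquad f(r)=r-\kappa\Psi(r).
\]
Since $1-\kappa c=\kappa+c$, we have $\kappa S\le F\le S$. We also denote
\[
\ell_n=\int_\T A_n\,dx,\qquad (E_n,J_n)=\int_\T A_nQ(U_n)\,dx .
\]
Integrating the first component of $W$ over $\T$, we obtain on $[s_n,s_{n+1})$
\begin{equation}\label{hol}
R-S-\sum\Psi(\eps^-)=\frac1\kappa\Bigl(\frac{E_n}2-\frac{\beta\ell_n}{2\alpha}\Bigr).
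\end{equation}
As $|j|\le m$ and $\Psi(r)\le r$, it follows that
\begin{equation}\label{equiv}
F\le R+C_o(E_n+\ell_n),\qquad R+S+\tv U\le C_o(F+E_n+\ell_n).
\end{equation}

\begin{remark}
In \cite{ABCD} the size of a wave is $|[\sigma]|$, and shocks are weighted by a constant. With the weight $1/c$, that functional is $R+c^{-1}\bigl(S-\sum\Psi(\eps^-)\bigr)$. By \eqref{hol} it equals $(1+1/c)F$ plus a term that is constant during a time step.
\end{remark}

\subsection{Decrease of the functional $F$}

The next lemma covers both the mergings and the projections.

\begin{lemma}\label{lem:inter}
Consider finitely many waves of any strengths. Let $R_i$ and $S_i$ be the total strengths of the $i$-rarefactions and of the $i$-shocks among them. Replace these waves by the waves $\eps_1,\eps_2$ with the same total jump, and let $D$ be the resulting decrease of $F$. Then $D\ge0$ and
\[
|\eps_i^+-R_i|\le\frac2\kappa D,\qquad |\eps_i^--S_i|\le\frac2\kappa D,\qquad i=1,2 .
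\]
\end{lemma}

\begin{proof}
Let $X_i=S_i-\eps_i^-$ and $Y_i=\Psi(S_i)-\sum\Psi(\delta^-)$, where $\delta$ ranges over the incoming $i$-waves. By convexity $Y_i\ge0$. By \eqref{c} we can write $\Psi(S_i)-\Psi(\eps_i^-)=c_iX_i$ with $0\le c_i\le c$. Then \eqref{RP} and the definition of $F$ give, with $i'=3-i$,
\begin{align}
\eps_i^+-R_i&=-X_i+Y_{i'}-c_{i'}X_{i'},\label{i1}\\
D&=(1-\kappa c_1)X_1+(1-\kappa c_2)X_2+\kappa(Y_1+Y_2).\label{i2}
\end{align}
We claim that
\begin{equation}\label{i3}
D\ge\frac\kappa2\bigl(|X_1|+|X_2|+Y_1+Y_2\bigr).
\end{equation}
This is clear if $X_1,X_2\ge0$. If $X_i<0$, then $\eps_i$ is a shock and $\eps_i^+=0$. By \eqref{i1} we get $X_{i'}>0$ and $|X_i|\le cX_{i'}$. Since $1-\kappa c-c=\kappa$, formula \eqref{i2} yields $D\ge\kappa(X_{i'}+Y_1+Y_2)$, and \eqref{i3} follows. The lemma is a consequence of \eqref{i1} and \eqref{i3}.
\end{proof}

Thus $F$ can increase only in step \emph{(iii)}, and by at most $C_o\|Z_n\|$. Here $\|\cdot\|$ is the total mass of a measure on $\T$. Let $D_n$ be the decrease of $F$ due to the mergings in the $n$-th time step. By Lemma~\ref{lem:inter}, the non-physical fronts of that step have total strength at most $C_oD_n$.

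\subsection{The source step}

Fix a final time $\bar s$ and a number $B$. We assume for the moment that $s_{n+1}\le\bar s$ and
\begin{equation}\label{boot}
\ell_i\le B,\quad \|U_i\|_{L^\infty}\le B\quad\text{for }i\le n,\qquad F\le B\ \text{ at all stages up to time }s_n .
\end{equation}
From now on $C$ denotes constants depending only on $K,M,B$. The symbol $o(1)$ denotes quantities that vanish as $h\to0$, uniformly in $n$, when $K,M,B,\tau,\bar s$ are fixed. We always take $h$ small in terms of these parameters.

By \eqref{boot} and \eqref{equiv}, on $[s_n,s_{n+1})$ we have $|\Gamma_n|\le CA_n$ and $R+S+\tv U\le C$. Hence
\begin{equation}\label{lip}
\|U(s)-U(s')\|_{L^1(A_ndx)}\le C|s-s'| .
\end{equation}
Moreover $\|U(s_n)-U_n\|_{L^\infty}\le C$ and $\ell_n\ge(1-2h)^n\ell_0$. It follows that all the states occurring in this step, and also $U_{n+1}$, are bounded by $C$. The same is true of the earlier steps, so $|\log A_i|\le M+C\bar s$ for $i\le n+1$.

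Let $\zeta_i=\|U(s_i)-U_i\|_{L^1(A_idx)}$. It is $O(h^2)$, except at the multiples of $\tau$, where a term $C\|A_i\|_{L^\infty}/N$ must be added. Therefore $\sum_{i\le n}\zeta_i=o(1)$.

\begin{proposition}\label{prop:step}
Assume \eqref{boot}. There are measures $r_n,\tilde r_n$ with
\[
\|r_n\|+\|\tilde r_n\|\le C(h^2+hD_n+\zeta_n)
\]
such that, with integrals over $(s_n,s_{n+1})$,
\begin{align}
A_{n+1}Q(U_{n+1})-A_nQ(U_n)+\partial_x\!\int H(U)\,ds&=\Bigl(-\beta A_n\!\int\rho\,ds,\,0\Bigr)+r_n,\label{bal}\\
A_{n+1}\eta(U_{n+1})-A_n\eta(U_n)+\partial_x\!\int q(U)\,ds&\ge A_n\!\int\Sigma(U)\,ds+\tilde r_n,\label{balent}\\
Z_n&=\Bigl(A_n\!\int\cK\,ds,\,0\Bigr)+\tfrac12r_n.\label{Z}
\end{align}
\end{proposition}

\begin{proof}
Away from the fronts $U_s=0$ and $U_x=-\Gamma_n$. Hence, during the step,
\[
A_n\partial_sQ(U)+\partial_xH(U)=-H_U(U)\Gamma_n+\mathcal R,
\]
where $\mathcal R(s)$ has the mass $[H]-\dot\xi\,[Q]$ at each front. By Lemmas~\ref{lem:front}\emph{(i)} and~\ref{lem:defined}, $\|\mathcal R(s)\|\le C(h+D_n)$. On the other hand, with $U^-=U(s_{n+1}-)$, Taylor's formula gives
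\[
A_{n+1}Q(U_{n+1})-A_nQ(U^-)=A_n\int\bigl(Q_U(U^-)\Xi(U)+(\alpha\rho-2)Q(U^-)\bigr)ds+O(h^2)A_n .
\]
We integrate the first identity in time and add the second. Under the integrals we replace $U^-$ and $U_n$ by $U(s)$, and outside we replace $U(s_n)$ by $U_n$. By \eqref{lip} the error in $L^1$ is at most $C(h^2+\zeta_n)$. Then \eqref{bal} follows from Lemma~\ref{lem:identity}.

The proof of \eqref{balent} is the same, since the contribution of the physical shocks is nonnegative. Finally, by the definitions of $\Gamma$ and $\Xi$, the measure $Z_n$ is one half of the left side of \eqref{bal} minus $\frac\beta{2\alpha}(A_{n+1}-A_n,0)$. This gives \eqref{Z}.
\end{proof}

\subsection{Control of the variations}

\begin{proposition}[Uniform bounds]\label{prop:global}
There is $B$, depending only on $K$ and $M$, such that for every $\tau$, $\bar s$ and small $h$ the bounds \eqref{boot} hold whenever $s_n\le\bar s$. Moreover,
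\begin{gather}
F+\tv U_n\le C_o(\tv U_o+E_0+\ell_0)+o(1),\label{unif}\\
\sum D_n\le C(1+\bar s),\qquad \sum(\|r_n\|+\|\tilde r_n\|)=o(1).\label{errors}
\end{gather}
\end{proposition}

\begin{proof}
We assume \eqref{boot} and obtain bounds at time $s_{n+1}$ that do not depend on $B$. Sums are taken over $i\le n$. At any stage up to time $s_{n+1}$, the quantity $F+\sum D_i$ (counting the completed steps) is bounded by
\begin{equation}\label{Fbound}
F(0)+C_o\sum\Bigl(\int_{s_i}^{s_{i+1}}\!\!\int_\T A_i|\cK|\,dx\,ds+\|r_i\|\Bigr),
\end{equation}
because of \eqref{Z}. Here $F(0)\le C_o(\tv U_o+E_0+\ell_0)$. For small $h$ the terms $ChD_i$ in $\|r_i\|$ are absorbed by $\sum D_i$. Since $|\cK|\le C$, we obtain \eqref{errors}.

Let $P_i=\int_{s_i}^{s_{i+1}}\int_\T A_i\rho\,dx\,ds$. By \eqref{bal} and the definition of $A_{i+1}$,
\begin{equation}\label{ode}
\begin{gathered}
E_{i+1}-E_i=-\beta P_i+O(\|r_i\|),\qquad J_{i+1}-J_i=O(\|r_i\|),\\
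\ell_{i+1}-\ell_i=\alpha P_i-2h\ell_i .
\end{gathered}
\end{equation}
Summing up and using \eqref{constraint}, we find $J_{n+1}=o(1)$ and
\[
E_{n+1}+\beta\sum P_i=E_0+o(1),\qquad \ell_{n+1}+2h\sum\ell_i\le\ell_0+\frac\alpha\beta E_0+o(1).
\]
As $|\cK|\le\beta/\alpha+\beta\rho$, the integrals in \eqref{Fbound} add up to at most $C_o(E_0+\ell_0)+o(1)$. By \eqref{equiv} and step \emph{(iii)} we deduce \eqref{unif} up to the index $n+1$. Let $M_1=M_1(K,M)$ be a bound for its right side.

It remains to bound $U_i=(\phi_i,\sigma_i)$ for $i\le n+1$. If $\|\phi_i\|_{L^\infty}>M_1+1$, then $\phi_i$ has one sign and $|\phi_i|\ge1$ everywhere, so that $|J_i|\ge E_i\tanh1$. This is impossible for small $h$, because $E_i$ is bounded below independently of $h$. Hence $\|\phi_i\|_{L^\infty}\le M_1+1$. Since $\rho\le m\le\rho\cosh2\phi$, we get
\[
\nu_i:=\frac1{E_i}\int_\T A_i\,\rho(U_i)\,dx\in[\nu_*,1],\qquad \nu_*=\frac1{\cosh(2M_1+2)} .
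\]
By \eqref{lip}, $P_i=h\nu_iE_i+O(h^2+h\zeta_i)$. So \eqref{ode} shows that $y_i=E_i/\ell_i$ satisfies
\[
y_{i+1}-y_i=h\,y_i\bigl(2-\nu_i(\beta+\alpha y_i)\bigr)+r_i',\qquad \sum|r_i'|=o(1).
\]
The factor $2-\nu_i(\beta+\alpha y_i)$ is positive for $y_i<3$ and negative for $y_i>2/(\alpha\nu_*)$, and each increment is $o(1)$. Therefore
\[
\tfrac12\min\{y_0,3\}\le y_i\le2\max\{y_0,2/(\alpha\nu_*)\}.
\]
Now $y_i$ is the mean of $m(U_i)$ for the measure $A_i\,dx$, and the oscillation of $\sigma_i$ is at most $M_1$. Hence $\|\sigma_i\|_{L^\infty}$ is bounded in terms of $K$ and $M$. Choosing $B$ larger than all these bounds, we conclude by induction on $n$.
\end{proof}

We fix this value of $B$. From now on $C$ depends only on $K$ and $M$; in particular $C^{-1}\ell_n\le E_n\le C\ell_n$.

\section{Decay, convergence and consistency}\label{sec:conv}

\subsection{Control of the total size of the rarefactions}

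A rarefaction that survives for a time $\tau$ has a width proportional to $\tau$, and the available length is of order $\ell_n$. All the other rarefactions are paid for by the decrease of $F$ or by the source. We now make this precise. Let $F^i$ be the value of $F$ after the projection at time $i\tau$, and let $\ell^i=\ell_n$ for $s_n=i\tau$.

\begin{proposition}\label{prop:decay}
There is $\theta\in(0,1)$, depending only on $K$ and $M$, such that for every $\tau\in(0,1]$ and $i\ge0$
\[
F^{i+1}\le\theta F^i+C\,\frac{\ell^i}\tau+o(1).
\]
\end{proposition}

\begin{proof}
On the interval $(i\tau,(i+1)\tau]$ we have $\ell_n\le C\ell^i$. By \eqref{Z} and \eqref{errors},
\begin{equation}\label{input}
\sum\|Z_n\|\le C\ell^i+o(1).
\end{equation}
Let $D$ be the decrease of $F$ due to the mergings in this interval and to the final projection. Then
\begin{equation}\label{D}
D\le F^i-F^{i+1}+C\ell^i+o(1).
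\end{equation}
Let $\eps_k$ be the strength of the $2$-wave produced in $I_k$ by the final projection, before splitting.

\smallskip\noindent\emph{Step 1: blocks.} We work on the covering line. Every physical $2$-front has a unique descendant at later times, and the order of these fronts is preserved. The $k$-th \emph{block} at time $s$ consists of the physical $2$-fronts whose descendants lie in $I_k$ just before the final projection. They are consecutive among the physical $2$-fronts. Let $R_k(s)$ and $S_k(s)$ be the total strengths of the rarefactions and of the shocks in the block.

Let $d_k$ be the sum of the following quantities: the decrease of $F$ due to the mergings in the block, its decrease due to the projection in $I_k$, and the total strength of the fronts that enter the block in step \emph{(iii)}. The entering fronts either come from $Z_n$ or were non-physical. So Lemma~\ref{lem:inter} and \eqref{input} give
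\begin{equation}\label{dk}
\sum_kd_k\le C(D+\ell^i)+o(1).
\end{equation}
If $\eps_k>0$, we apply Lemma~\ref{lem:inter} to the projection and to each merging after time $s$, and obtain
\begin{equation}\label{RS}
R_k(s)\ge\eps_k-Cd_k,\qquad S_k(s)\le Cd_k .
\end{equation}

\noindent\emph{Step 2: spreading.} Let $z_k(s)$ be the integral of $A_n\,\omega(U)$ between the first and the last front of the block, with $z_k=0$ if the block is empty. These intervals do not overlap on $\T$, so $\sum_kz_k\le C\ell^i$.

Consider the gap between two consecutive fronts of the full list. There $U_s=0$, so the integral of $A_n\omega$ over the gap has derivative
\[
\Pi_r(\text{left front})-\Pi_l(\text{right front})+\int_{\text{gap}}\partial_x\tilde\omega\,dx .
\]
For a non-physical front we mean $\Pi=\tilde\omega-\omega$. In the gap $|\partial_x\tilde\omega|\le C|\Gamma_n|\le CA_n\omega$. We add over the gaps and use Lemma~\ref{lem:front}\emph{(ii)}, \emph{(iii)}. The physical $1$-shocks give no contribution. Every rarefaction of the block, except possibly the last front, gives a positive one. Hence
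\begin{equation}\label{zk}
\dot z_k\ge\frac{R_k-h}C-C(S_k+z_k+a_k).
\end{equation}
Here $a_k(s)$ is the sum of $\eps^2$ over the physical $1$-rarefactions, and of $|\eps|$ over the non-physical fronts, that lie between the ends of the block. By Lemma~\ref{lem:defined} and \eqref{errors},
\[
\sum_k\int a_k\,ds\le Ch\Bigl(1+\sum D_n\Bigr)=o(1).
\]
The function $z_k$ is continuous at the interactions. In step \emph{(iii)} the density $A_n\omega$ changes by a factor $1+O(h)$ and the interval can only grow, so $z_k(s_n+)\ge(1-Ch)z_k(s_n-)$.

\smallskip\noindent\emph{Step 3: conclusion.} We integrate \eqref{zk} over a time $\tau\le1$, use \eqref{RS}, and evaluate $z_k$ just before the final projection. This gives
\[
\tau\,\eps_k^+\le C\Bigl(z_k+\tau d_k+\tau h+\int a_k\,ds\Bigr).
\]
Summing over $k$, by \eqref{dk} and $Nh\to0$ we find $\sum_k\eps_k^+\le C(D+\ell^i/\tau)+o(1)$. The same estimate holds for the first family. Indeed, Lemma~\ref{lem:front} has a mirror version under $(x,\phi)\mapsto(-x,-\phi)$, and the direction of the non-physical fronts played no role.

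Thus $R\le C(D+\ell^i/\tau)+o(1)$ after the projection. By \eqref{equiv} and \eqref{D},
\[
F^{i+1}\le C_1(F^i-F^{i+1})+C\ell^i/\tau+o(1),
\]
where $C_1$ depends only on $K$ and $M$. We take $\theta=C_1/(1+C_1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and a comparison}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We fix $\tau\in(0,1]$ such that $\theta e^{2\tau}<1$, and denote the approximate solutions by $U^h$.

\smallskip\noindent\emph{Existence.} On bounded time intervals the functions $U^h$ are bounded in $L^\infty$ and in $BV$, by constants depending only on $K$ and $M$. By \eqref{lip} and the bound on $\sum\zeta_n$, they are Lipschitz in time with values in $L^1$, up to errors $o(1)$. By Helly's theorem and a diagonal argument, along a sequence $h\to0$ we have $U^h(s)\to U(s)$ in $L^1$ for every $s\ge0$. The limit is locally Lipschitz in time and $U(0)=U_o$. The functions $U_n$, with $s_n\to s$, have the same limit, and
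\[
A_n\to A=A_o\exp\int_0^s(\alpha\rho-2)\,ds\qquad\text{in }L^1 .
\]
We multiply \eqref{bal} and \eqref{balent} by a test function evaluated at $s_n$, nonnegative in the second case, and sum by parts. By \eqref{errors}, the limit is an entropic solution.

Let $\ell=\int A\,dx$, $E=\int Am\,dx$, $y=E/\ell$ and $\nu=E^{-1}\int A\rho\,dx$. Then $\int Aj\,dx=0$, $C^{-1}\le y\le C$, $\nu_*\le\nu\le1$ and
\begin{equation}\label{ODE}
E'=-\beta\nu E,\qquad \ell'=(\alpha\nu y-2)\ell,\qquad (1/y)'=\alpha\nu-(2-\beta\nu)/y .
\end{equation}

\noindent\emph{Proof of (i).} By \eqref{ODE}, $\ell(i\tau)\le e^{2\tau}\ell((i+1)\tau)$. So Proposition~\ref{prop:decay} shows that the ratios $X^i=\limsup_{h\to0}F^i/\ell(i\tau)$ satisfy $X^{i+1}\le\theta e^{2\tau}X^i+C$. Hence they are bounded by $C$. By \eqref{equiv}, \eqref{input} and lower semicontinuity,
\begin{equation}\label{TVl}
\tv U(s)\le C\ell(s)\le CE(s).
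\end{equation}
The total momentum vanishes, so $\|\phi\|_{L^\infty}\le\tv\phi\le CE$. Since $m=\rho(1+(1+K)\sinh^2\phi)$, this implies $1-\nu\le CE^2$. Now $E\le Ce^{-\beta\nu_*s}$ by \eqref{ODE}, so $1-\nu$ is integrable. Using \eqref{ODE} once more, we get $E\le Ce^{-\beta s}$. Finally $\log\varrho=2(\sigma-\mu-s)$ and $\tv\mu\le E/2$ by \eqref{E1}. This proves \emph{(i)}.

\smallskip\noindent\emph{Proof of (ii).} Since $2-\beta=3\alpha$, the last equation in \eqref{ODE} reads
\begin{equation}\label{y}
\Bigl(\frac1y-\frac13\Bigr)'=-3\alpha\Bigl(\frac1y-\frac13\Bigr)+O(1-\nu).
\end{equation}
As $1-\nu\le Ce^{-2\beta s}$, we obtain $|y-3|\le Ce^{-\beta_*s}$. The number $y$ is a mean of $m$, so \emph{(i)} and \eqref{TVl} give $|U-\bar U|\le Ce^{-\beta_*s}$. By \eqref{E1},
\[
|\mu_s-\beta|+|\lambda_s-1|\le Ce^{-\beta_*s}.
\]
Integration in time gives \emph{(ii)}. The limit $\mu_\infty$ is constant because $\tv\mu\to0$.

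\smallskip\noindent\emph{Proof of (iii).} We use the relative entropy method \cite{Dafermos}. Let $\bar\eta=3^{1/(1+K)}$ and
\[
\mathcal H(U)=\frac{\bar\eta}{1+K}\Bigl(\frac m3+K\Bigr)-\eta .
\]
The first term is the tangent at $m=3$ to the strictly concave function $m^{1/(1+K)}$. Moreover,
\[
\frac{\eta^{1+K}}m=\frac{\cosh^{1+K}\phi}{1+(1+K)\sinh^2\phi}\le\frac{1+\frac{1+K}2\sinh^2\phi}{1+(1+K)\sinh^2\phi}.
\]
Hence $\mathcal H$ is comparable to $|U-\bar U|^2$ on compact sets. By \eqref{system} and \eqref{entropy},
\[
\frac d{ds}\int_\T A\mathcal H\,dx\le\int_\T A\Bigl\{\frac{\bar\eta}{1+K}\Bigl(K(\alpha\rho-2)-\frac{\beta\rho}3\Bigr)-\Sigma\Bigr\}dx .
\]
The two terms in braces are even in $\phi$. At $\bar U$ both have the value $-\beta\bar\eta$ and the derivative $\bar\eta(\alpha K-\beta/3)/(1+K)$ with respect to $\rho$. So their difference is at most $C\mathcal H$. By Gronwall's lemma and $A\ge e^{-M-2s}$,
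\[
\|U(s)-\bar U\|_{L^2}\le Ce^{C_2s}\|U_o-\bar U\|_{L^2},
\]
with $C_2=C_2(K,M)$. The left side is also bounded by $Ce^{-\beta_*s}$. Interpolating, we get \emph{(iii)} with $\vartheta=\beta_*/(\beta_*+C_2)$.
\end{proof}

We now compare Theorem~\ref{thm:main} with earlier results. The bounds on the total variation in \cite{BLSS,GrL} hold on bounded time intervals, with constants depending on the interval. In plane symmetry, \eqref{unif} gives instead
\[
\sup_{s\ge0}\tv U(s)\le C_o\bigl(\tv U_o+E(0)+\ell(0)\bigr),
\]
which is linear in the data and has a constant depending only on $K$. On the other hand, \cite{LR,GrL} allow gravitational waves, and \cite{LR} also allows the vacuum.

The conformal time of \eqref{FLRW} grows like $t^\beta$. So the rate in \emph{(i)} is the one found by Glimm and Lax \cite{GL} for periodic solutions of small oscillation on a flat background. Here it holds for large data and with self-gravitation. For $K\ge1/3$ the rate in \emph{(ii)} is optimal. Indeed, homogeneous solutions with $\phi=0$ have $\rho=y$ and satisfy \eqref{y} with no error term.

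\appendix
\section{A geometric interpretation of the wave measure}

This appendix explains the choice of $\Gamma$ and $\Xi$; it is not used in the proofs. On the $(t,x)$-cylinder consider the metric and the density
\[
\hat g=t^{-4K/(1-K)}\bigl(-e^{2\mu}dt^2+e^{2\lambda}dx^2\bigr),\qquad \hat\varrho=t^{2(1+K)/(1-K)}\varrho .
\]
This rescaling absorbs the expansion of the symmetry orbits. Write $\Gamma=(\Gamma^1,\Gamma^2)$ and $\Xi=(\Xi^1,\Xi^2)$. By \eqref{E1}, the connection form of $\hat g$ in the frame adapted to the foliation is
\[
\varpi=A\Gamma^1dx-\Xi^1ds,
\]
and
\[
\tfrac12\,d\log\hat\varrho=d\sigma+A\Gamma^2dx-\Xi^2ds .
\]
Hence $W$ is the spatial part of $(d\phi+\varpi,\frac12d\log\hat\varrho)$, which is the covariant derivative of the fluid state for $\hat g$. By \eqref{system}, the curvature form is $d\varpi=A\cK\,ds\wedge dx$. Integrating \eqref{ODE}, we find
\[
\int_0^\infty\!\!\int_\T A|\cK|\,dx\,ds\le\frac\beta{2\alpha}\,\ell(0)+\frac32\,E(0).
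\]
In these terms, Proposition~\ref{prop:global} says that the weighted functional grows at most by a multiple of the total absolute curvature of $\hat g$, and that this curvature is finite.

\end{document}
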